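\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ad}{\mathbf{A}}
\newcommand{\Tor}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\HB}{\mathsf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
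\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}

\title{Rational points and spherical universal torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 14G05; Secondary 11G50, 14L24, 14M27}
\keywords{Manin's conjecture, Cox rings, spherical varieties, torus quotients}

\begin{document}

\begin{abstract}
We prove Manin's conjecture over the rationals, with Peyre's constant and equidistribution, for smooth projective varieties whose universal torsor is split spherical with connected Borel stabilizers. The varieties themselves need not carry any vector field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin's conjecture \cite{FMT} predicts how many rational points of bounded height lie on a Fano variety. In low codimension and many variables one has the circle method. Otherwise, most known cases come from one of two sources. The first is a group acting with a dense orbit. This settles flag varieties \cite{FMT}, toric varieties \cite{BT}, toric bundles over flag varieties \cite{ST}, and many compactifications of groups \cite{CLT,STT,GMO,TT,Wang,TTT}. The second is the universal torsor \cite{Sal}. It requires no symmetry, but the resulting Diophantine problem is usually solved from explicit equations, as in \cite{Bre,Segre,BBDG1,BBDG2}.

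A torsor can be far more symmetric than its base. The split quintic del Pezzo surface has finitely many automorphisms, yet its universal torsor is open in the cone over $\Gr(2,5)$ \cite{Sko}. In this paper we show that symmetry of the torsor is enough.

Let $X$ be a smooth, projective, geometrically integral variety of positive dimension over $\QQ$. Assume that $\Pic(X)=\Pic(X_{\overline\QQ})$ is free of rank $\rho$, and that the Cox ring of $X$ is finitely generated. The torus $S$ with character group $\Pic(X)$ acts on $\widehat X=\Spec\Cox(X)$, and the universal torsor $\Tor\to X$ is an open subset of $\widehat X$.

\begin{definition}\label{def:main}
Say that $X$ \emph{has a spherical torsor} if there is a split connected reductive group $G$ over $\QQ$ acting on $\widehat X$, with a split maximal torus $T$ and a Borel subgroup $B\supseteq T$, such that
\begin{enumerate}
\item $S$ is a subtorus of $T$, compatibly with the actions on $\widehat X$;
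\item $B$ has a dense orbit $V\subseteq\widehat X$; and
\item the stabilizers in $B$ of the geometric points of $V$ are connected.
\end{enumerate}
\end{definition}

We do not ask that $S$ be central in $G$. So in general $G$ neither preserves $\Tor$ nor acts on $X$.

\begin{theorem}\label{thm:main}
Assume $X$ has a spherical torsor. Then $-K_X$ is big, and there is a dense open set $X^\circ\subseteq X$ with the following property. If $H$ is the height attached to a continuous adelic metric on $-K_X$, and $\Psi\in C(X(\ad))$, then
\begin{equation}\label{eq:main}
\lim_{\HB\to\infty}\frac{1}{\HB(\log\HB)^{\rho-1}}\sum_{x\in X^\circ(\QQ):\ H(x)\le\HB}\Psi(x)=\alpha(X)\int_{X(\ad)}\Psi\,d\tau_H .
\end{equation}
Here $\alpha(X)$ and $\tau_H$ are Peyre's cone constant and Tamagawa measure \textup{(\S\ref{sub:heights})}.
\end{theorem}

For $\Psi=1$ this is Manin's conjecture with Peyre's constant. Examples are supplied by the next result, in which $S_0$ may be trivial.

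\begin{corollary}\label{cor:quot}
Let $X_0$ be a smooth projective spherical variety under a split reductive group over $\QQ$, with $\Pic(X_0)=\Pic((X_0)_{\overline\QQ})$ and with connected generic Borel stabilizers. Let $S_0$ be a subtorus of a split maximal torus, and fix an $S_0$-linearized ample line bundle. Assume that $S_0$ acts freely on the semistable locus $X_0^{\rm ss}$, and that $X_0\setminus X_0^{\rm ss}$ has codimension at least $2$. If $X=X_0^{\rm ss}/S_0$ is not a point, then Theorem~\ref{thm:main} applies to $X$.
\end{corollary}

\begin{remark}\label{rem:limits}
Condition (3) cannot be dropped. The Hilbert scheme of two points in $\PP^2$ satisfies (1) and (2), but there one must discard a Zariski dense thin set \cite{LeR}. We treat only the field $\QQ$ and split groups, and our proof gives no error term.
\end{remark}

The closest earlier work is that of Takloo-Bighash, Tanimoto, and Tschinkel \cite{TTT}. Over any number field, they treat compactifications of solvable groups (under a normal crossings hypothesis in the mixed case), of semisimple groups (using a height inequality of Vojta type), and of $H\backslash G$ where $G$ is simply connected semisimple and $H$ is connected reductive with spherical derived group. All of these varieties have a dense orbit. Blomer, Br\"udern, Derenthal, and Gagliardi \cite{BBDG1,BBDG2} treat families of spherical Fano varieties of small rank through the equations of their torsors. For the split quintic del Pezzo surface, see de la Bret\`eche \cite{Bre} and, for equidistribution, Bernert, Derenthal, and Wilsch \cite{BDW}. Corollary~\ref{cor:quot} goes beyond these results already for $S_0=1$, since the open orbit may have non-reductive stabilizers and any rank. For $S_0\ne1$ it reaches varieties of arbitrarily large dimension with no vector fields (Example~\ref{ex:coll}).

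We now sketch the proof. Points of $X$ with given multi-height correspond to integral points of $\widehat X$ in a region $\mathcal Ks$, where $\mathcal K$ is a fixed compact set and $s\in S(\RR)$ is large. We choose $B$ according to the Weyl chamber containing $s$. Let $N$ be its unipotent radical. After averaging over $N(\QQ)\backslash N(\ad)$, the count becomes a sum over the values of the basic $B$-eigenfunctions $f_j$. These values are independent integers, so the average is easy to evaluate (\S\ref{sec:average}).

The work lies in removing the average (\S\ref{sec:remove}). Along a root that is nontrivial on $S$, the region is long and there is nothing to do. Along a root $\beta$ that is trivial on $S$, we expand in Fourier series. Because $X$ is projective, there is an index $j$ such that a prime $p$ dividing $f_j(x)$ can be traded for a factor $p^e$, with $e\ge1$, in the \emph{numerator} of the frequency (Lemma~\ref{lem:num}). One nonzero Fourier coefficient thus produces many large ones. This contradicts Parseval's identity, once we have a bound that is uniform over all adelic translates. We obtain that bound from reduction theory, and this is where (3) is used most seriously. Finally, a geometric sieve along the long roots takes us from $\widehat X$ to $\Tor$ (\S\ref{sec:final}).

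Some of these ideas have precedents. The splitting into a unipotent average and nonzero harmonics is that of Tanimoto and Tschinkel \cite{TT}. For the $ax+b$ group, Wang \cite[\S5]{Wang} found cancellation in the nonzero harmonics by varying the numerator of the frequency. Translated height boxes, induction along a central series, and first contacts with a divisor at large primes all appear in \cite{TTT}. The sieve follows Ekedahl \cite{Eke} and Poonen \cite{Poo}.

\subsection{Conventions}
Groups act on varieties from the right, and on functions by $(g\cdot h)(y)=h(yg)$. We write $\ad$ for the adeles of $\QQ$, and fix a nontrivial character $\psi$ of $\ad/\QQ$. For a unipotent group $U$, the quotient $[U]=U(\QQ)\backslash U(\ad)$ carries its invariant probability measure. The root subgroup of a root $\gamma$ is parameterized by $u_\gamma$. We write $\nu(h)$ for $\int h\,d\nu$.

We fix a finite set of places $\Sigma\ni\infty$ outside which all our varieties, maps, inclusions, and dimension statements spread out. Only finitely many occur, and we enlarge $\Sigma$ when convenient. Implied constants may depend on $X$, $G$, and these models.

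\section{Background}\label{sec:back}

\subsection{Geometry}
We use the following facts about Cox rings \cite[Chapter 1]{ADHL}. The variety $\widehat X$ is normal and geometrically factorial, and its units are constant. The set $\widehat X\setminus\Tor$ has codimension at least $2$, and is the common zero set of $H^0(X,\ell)$ for any very ample class $\ell$. The effective cone $\Lambda\subseteq\Pic(X)\otimes\RR$ is generated by the $S$-weights of $\Cox(X)$, so it is polyhedral.

Let $Y$ be the smooth locus of $\widehat X$. It is $G$-stable and contains $\Tor$ and $V$. By factoriality, $Y$ has a nowhere vanishing top form $\omega$, unique up to scalars. So $g^*\omega=\kappa(g)\omega$ for a character $\kappa$ of $G$. The restriction of $\kappa$ to $S$ is $-K_X$, because the canonical bundle of $\Tor$ is equivariantly the pullback of that of $X$.

Spherical varieties have rational singularities and finitely many $B$-orbits (see \cite{Per,Kno}). Being factorial, $\widehat X$ is then Gorenstein, hence canonical. A Mori dream space whose Cox ring is log terminal is of Fano type \cite[Theorem 1.1]{GOST}. Thus $-K_X$ is big.

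\begin{lemma}\label{lem:structure}
There are finitely many absolutely irreducible $B$-eigenfunctions $f_j\in\Cox(X)$, indexed by a nonempty set $J$ and with weights $\chi_j$, such that the following hold.
\begin{enumerate}
\item We have $V=\{\prod_jf_j\ne0\}$, and every $B$-eigenfunction is a constant times a monomial in the $f_j$. Each $\chi_j|_S$ is a nonzero effective class.
\item There are cocharacters $\lambda_j$ of $T$ with $\pair{\chi_i}{\lambda_j}=\delta_{ij}$.
\item The fibers of $f=(f_j)\colon V\to\GG_m^J$ are $N$-orbits. Over any field $k\supseteq\QQ$, the $k$-points of the fiber over a $k$-point form a single $N(k)$-orbit. Also, $V\cong\GG_m^J\times\Aff^r$ for some $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): An orbit of a solvable group is affine, so $\widehat X\setminus V$ is a divisor. Its geometric components are cut out by eigenfunctions $f_j$, and the divisor of any eigenfunction is supported on them. Each eigenspace has dimension at most one, and $T$ is split, so the $f_j$ can be taken over $\QQ$. The degree zero part of $\Cox(X)$ is $\QQ$, so $\chi_j|_S\ne0$.

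(2): The $\chi_j$ are independent, since $B$-invariant rational functions are constant. They generate the group of characters of $B$ that are trivial on a stabilizer $B_x$, where $x\in V$. As $B_x$ is connected, this group is saturated.

(3): The common kernel of the $\chi_j$ in $B$ is $B_xN$, so the fiber through $x$ is $xN$. In characteristic zero, a homogeneous space of a unipotent group is an affine space, and the rational points of the group act transitively on its rational points. Finally, the $\lambda_j$ trivialize $f$.
\end{proof}

Let $D=Y\setminus V$.

\subsection{Chambers}\label{sub:chambers}
Let $\fa=\Hom(\Pic(X),\RR)$, with the Lebesgue measure $d\sigma$ normalized by $\Hom(\Pic(X),\ZZ)$. Let $\Lambda^\vee\subseteq\fa$ be the dual cone of $\Lambda$. For $\sigma\in\fa$ we always write $s=\exp(\sigma)\in S(\RR)$. We view $s$ as an element of $G(\ad)$ with trivial finite components.

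Let $L$ be the centralizer of $S$ in $G$. Its roots are the roots of $G$ that are trivial on $S$. The remaining roots cut $\fa$ into finitely many open \emph{chambers}. Given a chamber $C$, choose $B\supseteq T$ so that $\pair{\gamma}{\sigma}\le0$ for all positive roots $\gamma$ and all $\sigma\in C$. Definition~\ref{def:main} holds for this $B$, since the Borel subgroups containing $T$ are conjugate under $G(\QQ)$. Let $R\subseteq N$ be generated by the root groups with $\pair{\gamma}{\sigma}<0$ on $C$. Then $P=LR$ is a parabolic subgroup containing $B$, with unipotent radical $R$.

Every $T$-weight of $\Cox(X)$ is a highest weight minus a sum of positive roots. So Lemma~\ref{lem:structure}(1) gives
\begin{equation}\label{eq:cone}
\overline C\cap\Lambda^\vee=\{\sigma\in\overline C:\ \pair{\chi_j}{\sigma}\ge0\text{ for all }j\in J\}.
\end{equation}
Call a sequence of $\sigma\in C$ \emph{deep} if $|\sigma|\to\infty$ and $\sigma/|\sigma|$ stays in a compact subset of the interior of $C\cap\Lambda^\vee$. Along a deep sequence,
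\begin{equation}\label{eq:deep}
\pair{\chi_j}{\sigma}\gg|\sigma|\quad(j\in J),\qquad -\pair{\gamma}{\sigma}\gg|\sigma|\quad(\gamma\text{ a root of }R).
\end{equation}

Intersect $\Tor$ with the dense orbits of all Borel subgroups containing $T$. The result is $S$-stable, and we let $X^\circ$ be its image in $X$. From now until \S\ref{sub:sum}, the chamber $C$ and the groups $B$, $N$, $P$, $R$ are fixed.

\subsection{Heights and Peyre's constant}\label{sub:heights}
We follow \cite{Pey,Sal}. Let $\mu_v=|\omega|_v$, a measure on $Y(\QQ_v)$. For each prime $p$, choose a compact open set $\Theta_p\subseteq\Tor(\QQ_p)$ that meets every fiber over $X(\QQ_p)$ in one $S(\ZZ_p)$-orbit, with $\Theta_p=\Tor(\ZZ_p)$ for $p\notin\Sigma$. Choose a continuous map $\eta\colon\Tor(\RR)\to\fa$ with $\eta(yt)=\eta(y)+\log|t|$ for $t\in S(\RR)$.

Each $x\in X(\QQ)$ has exactly $2^\rho$ lifts $y\in\Tor(\QQ)$ lying in every $\Theta_p$. Put $\mathbf h(x)=\eta(y)$. A section of $-K_X$ is a function of weight $\kappa$ on $\Tor$. Taking its absolute value on $\Theta_p$, and on $\eta^{-1}(0)$, defines an adelic metric on $-K_X$ with height
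\[
H_0(x)=e^{\pair{\kappa}{\mathbf h(x)}}.
\]
Let $\tau_v$ be the local Tamagawa measures of this metric. Integration along the fibers of $\Tor\to X$ gives, for $\Psi_v\in C(X(\QQ_v))$ and $w\in C_c(\fa)$,
\begin{equation}\label{eq:tam}
\begin{split}
\int_{\Theta_p}\Psi_p\,d\mu_p&=(1-p^{-1})^\rho\,\tau_p(\Psi_p),\\
\int_{\Tor(\RR)}\Psi_\infty\cdot(w\circ\eta)\,d\mu_\infty&=2^\rho\,\tau_\infty(\Psi_\infty)\int_\fa w(\sigma)e^{\pair{\kappa}{\sigma}}\,d\sigma .
\end{split}
\end{equation}
Peyre's measure is $\tau_{H_0}=\tau_\infty\prod_p(1-p^{-1})^\rho\tau_p$. For any other metric, $H/H_0$ is a positive continuous function on $X(\ad)$, and $\tau_H=(H_0/H)\tau_{H_0}$. Lastly, $\alpha(X)$ is the volume of the compact polytope $\{\sigma\in\Lambda^\vee:\pair{\kappa}{\sigma}=1\}$ for the measure $d\sigma/d\kappa$. The usual cohomological factor is $1$, because $\Pic(X_{\overline\QQ})$ is a trivial Galois module.

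\subsection{Two analytic tools}
The first is reduction theory for the split group $L$ \cite{God}. There are compact sets $\mathfrak F\subseteq(N\cap L)(\ad)$ and $\mathfrak K\subseteq L(\ad)$, and a constant $c>0$, such that
\begin{equation}\label{eq:siegel}
L(\ad)=L(\QQ)\,\mathfrak F\,A^+\,\mathfrak K,
\end{equation}
where $A^+$ is the set of $a\in T(\RR)^0$ with $\alpha(a)\ge c$ for all simple roots $\alpha$ of $L$. We may take $\mathfrak F$ to have positive measure. The second tool is the inequality of Salem and Zygmund \cite{SZ}.

\begin{lemma}\label{lem:SZ}
Let $\xi_1,\dots,\xi_n$ be independent complex random variables of mean zero with $|\xi_k|\le1$. Let $q_1,\dots,q_n\in[1,Q]$ be integers. Then
\[
\EE\sup_{\theta\in\RR}\Bigl|\sum_k\xi_ke^{2\pi iq_k\theta}\Bigr|\ll\sqrt{n\log(2nQ)}.
\]
\end{lemma}

\begin{proof}
The derivative in $\theta$ is $O(nQ)$. So it suffices to consider $O(nQ)$ equally spaced values of $\theta$. Apply Hoeffding's inequality at each, and take a union bound.
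\end{proof}

\section{Geometric observations}\label{sec:geom}

Our first lemma is the source of all cancellation in the paper.

\begin{lemma}\label{lem:num}
Let $\beta$ be a root of $L$. Then there are $j_0\in J$ and a cocharacter $\lambda$ of $T$ such that $\pair{\chi_j}{\lambda}=\delta_{jj_0}$ for all $j$, and $\pair{\beta}{\lambda}<0$.
\end{lemma}

\begin{proof}
If $\beta$ is not in the rational span of the $\chi_j$, take any $j_0$, and add to $\lambda_{j_0}$ a suitable cocharacter orthogonal to all $\chi_j$. Otherwise write $\beta=\sum c_j\chi_j$. Restricting to $S$ gives $\sum c_j\chi_j|_S=0$. The classes $\chi_j|_S$ are nonzero and effective, so they have positive degree with respect to an ample class. Since $\beta\ne0$, some $c_{j_0}$ is negative. Take $\lambda=\lambda_{j_0}$.
\end{proof}

For a simple root $\alpha$ of $L$, let $P_\alpha=B\cup Bw_\alpha B$ be the minimal parabolic subgroup, with $w_\alpha\in L(\QQ)$. The next proof uses the rank one reduction of \cite{Kno}.

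\begin{lemma}\label{lem:disjoint}
Let $O\ne V$ be a $B$-orbit in $VP_\alpha$. Then $O$ has codimension one, and $\overline Ow_\alpha\cap O=\emptyset$.
\end{lemma}

\begin{proof}
Work over $\overline\QQ$. Let $\Gamma$ be the stabilizer in $P_\alpha$ of a point $x\in V$. The $B$-orbits in $VP_\alpha=\Gamma\backslash P_\alpha$ correspond to the $\Gamma$-orbits in $P_\alpha/B\cong\PP^1$. Under this correspondence $V$ gives the open orbit, which contains the base point, and $O$ gives a finite orbit. So $O$ is closed in $VP_\alpha$, of codimension one.

Suppose the finite orbit has more than one point. The image of $\Gamma$ in $\PGL_2$ is infinite, so it must be the normalizer of a torus. The stabilizer of the base point in this image then has order two. But it is a quotient of $\Gamma\cap B=B_x$, which is connected.

So $O=xg_0B$ for some $g_0\in P_\alpha$ with $\Gamma g_0B=g_0B$. If $Ow_\alpha$ met $O$, then $g_0bw_\alpha\in g_0B$ for some $b\in B$, which is absurd. Since $\overline Ow_\alpha\cap VP_\alpha=Ow_\alpha$, the lemma follows.
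\end{proof}

\begin{lemma}\label{lem:raise}
Let $O\ne V$ be a $B$-orbit in $VP$ defined over $\QQ$. Then there are a simple root $\alpha$ of $L$, and a $B$-orbit $O'\subseteq OP_\alpha$ of dimension $\dim O+1$ defined over $\QQ$, such that $O$ is covered by finitely many $L(\QQ)$-translates of $Ow_\alpha\cap O'$.
\end{lemma}

\begin{proof}
The closure of $O$ is not $P$-stable, because $VP$ is a single $P$-orbit. The group $P$ is generated by $B$ and the $P_\alpha$. So for some $\alpha$ the irreducible set $OP_\alpha=O\cup Ow_\alpha B$ has dimension $\dim O+1$. Let $O'$ be its dense $B$-orbit. Then $O_1=O\cap O'w_\alpha^{-1}$ is open in $O$ and nonempty. It is $R$-stable, since $w_\alpha$ normalizes $R$. Hence $O=O_1\cdot(B\cap L)$. The group $(B\cap L)(\QQ)$ is Zariski dense in $B\cap L$, so finitely many of the translates of $O_1$ by this group cover $O$.
\end{proof}

We end with the unstable locus $Z=Y\setminus\Tor$. It is $L$-stable, since $L$ preserves each $H^0(X,\ell)$. Multiplying root groups in a fixed order gives an isomorphism $\mathbf r\colon\Aff^k\to R$. For $x\in Y$, let
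\[
Z_x=\{t\in\Aff^k:\ x\mathbf r(t)\in Z\},\qquad Z^\flat=\{x\in Y:\ Z_x=\Aff^k\}.
\]

\begin{lemma}\label{lem:unstable}
The set $Z^\flat$ is closed and $B$-stable, of codimension at least $2$. If $x\in V$, then $Z_x$ has codimension at least $2$ in $\Aff^k$ (or is empty).
\end{lemma}

\begin{proof}
The dimension of $Z_x$ is constant along $P$-orbits, because $Z$ is $L$-stable and $L$ normalizes $R$. The first claim follows, as $Z^\flat=\bigcap_{r\in R}Zr$. The action map $Y\times R\to Y$ is smooth, so the preimage of $Z$ has codimension at least $2$. This gives the second claim for general $x$, and hence for all $x\in V$.
\end{proof}

\section{Local calculations and unipotent averages}\label{sec:average}

Let $p\notin\Sigma$. For $\mathbf k\in\ZZ_{\ge0}^J$ with sum $|\mathbf k|$, put
\[
E_p(\mathbf k)=\{y\in Y(\ZZ_p):\ v_p(f_j(y))=k_j\text{ for all }j\},\qquad w_p(\mathbf k)=\frac{p^{|\mathbf k|}\mu_p(E_p(\mathbf k))}{(1-p^{-1})^{|J|}}.
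\]
By Lemma~\ref{lem:structure}(2), $T(\ZZ_p)$ maps onto $(\ZZ_p^\times)^J$. So the pushforward under $f$ of $\mu_p|_{Y(\ZZ_p)}$ has density $w_p(v_p(\cdot))$ with respect to additive Haar measure on $\ZZ_p^J$.

\begin{lemma}\label{lem:local}
We have $w_p(\mathbf 0)=1$. If $|\mathbf k|=1$, then $w_p(\mathbf k)=1+O(p^{-1/2})$. Moreover, $\sum_{|\mathbf k|\ge2}p^{-|\mathbf k|}w_p(\mathbf k)\ll p^{-2}$.
\end{lemma}

\begin{proof}
The first claim follows from $E_p(\mathbf 0)=V(\ZZ_p)$ and Lemma~\ref{lem:structure}(3). The singular locus of $D$ has codimension at least $2$ in $Y$, so the points reducing into it have measure $O(p^{-2})$. On the residue disc of a smooth point of $D$, the function $\prod_jf_j$ is a local coordinate. There it has valuation at least $2$ on a proportion $1/p$ of the disc. Now apply the Lang--Weil estimate to the geometrically irreducible divisors $\{f_j=0\}$.
\end{proof}

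In particular, $\mu_p(Y(\ZZ_p))=1+O(p^{-3/2})$. So $\mu=\prod_v\mu_v$ is a Radon measure on $Y(\ad)$, and
\begin{equation}\label{eq:muinv}
\mu(g\cdot h)=|\kappa(g)|^{-1}\mu(h)\qquad(g\in G(\ad)),
\end{equation}
where $|\cdot|$ is the idelic norm. For $h\in C_c(Y(\ad))$ and $\sigma\in\fa$, define
\[
\nu_\sigma(h)=e^{-\pair{\kappa}{\sigma}}\sum_{x\in V(\QQ)}h(xs^{-1}),\qquad
\overline\nu_\sigma(h)=e^{-\pair{\kappa}{\sigma}}\int_{[N]}\sum_{x\in V(\QQ)}h(xns^{-1})\,dn.
\]
Call $h$ \emph{standard} if $h=\prod_vh_v$ with all $h_v\ge0$, where $h_p$ is locally constant for all $p$ and is the indicator of $Y(\ZZ_p)$ for almost all $p$. Any $h\in C_c(Y(\ad))$ is a uniform limit of linear combinations of standard functions with supports in one compact set. For $E\subseteq Y(\ZZ_p)$, we write $\one_E$ for the indicator of the condition $y_p\in E$.

\begin{proposition}\label{prop:average}
Let $h\in C_c(Y(\ad))$.
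\begin{enumerate}
\item For all $\sigma\in\fa$ we have $\overline\nu_\sigma(|h|)\ll_h1$. If $p$ is large in terms of $h$, and $E\subseteq Y(\ZZ_p)$ is compact, open, and $T(\ZZ_p)$-stable, then $\overline\nu_\sigma(|h|\one_E)\ll_h\mu_p(E)$.
\item We have $\overline\nu_\sigma(h)\to\mu(h)$ as $\min_j\pair{\chi_j}{\sigma}\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $h$ is standard, with $h_p$ the indicator of $Y(\ZZ_p)$ outside a finite set $\Sigma'\supseteq\Sigma$. For $\mathbf n\in(\QQ_v^\times)^J$, let $\phi_v(\mathbf n)$ be the integral of $h_v$ over $f^{-1}(\mathbf n)(\QQ_v)$ against the $N$-invariant form $\omega/df$. Then $\phi_v$ is continuous, and is a density for $f_*(h_v\mu_v)$. Let $Q_j=e^{\pair{\chi_j}{\sigma}}$ and $\mathbf Q=(Q_j)$. Unfold $[N]$ on each fiber of $f$, using Lemma~\ref{lem:structure}(3) and the fact that unipotent groups have Tamagawa number one. With coordinatewise operations, we get
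\[
\overline\nu_\sigma(h)=\frac1{\prod_jQ_j}\sum_{\mathbf n\in(\QQ^\times)^J}\phi_\infty(\mathbf n/\mathbf Q)\prod_p\phi_p(\mathbf n).
\]
Write $\prod_{p\notin\Sigma'}w_p(v_p(\mathbf n))=\sum_{\mathbf d\mid\mathbf n}\epsilon(\mathbf d)$, where $\mathbf d$ runs over tuples of positive integers prime to $\Sigma'$, and $\epsilon$ is multiplicative. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:eps}
\sum_{\mathbf d}\frac{|\epsilon(\mathbf d)|}{\prod_jd_j}\ll1,\qquad\sum_{\mathbf d}\frac{\epsilon(\mathbf d)}{\prod_jd_j}=\prod_{p\notin\Sigma'}\mu_p(Y(\ZZ_p)),
\end{equation}
with an implied constant independent of $\Sigma'$. Thus
\begin{equation}\label{eq:unfold}
\overline\nu_\sigma(h)=\frac1{\prod_jQ_j}\sum_{\mathbf d}\epsilon(\mathbf d)\sum_{\mathbf n\in(\ZZ[1/\Sigma']\setminus0)^J}\phi_\infty(\mathbf d\mathbf n/\mathbf Q)\prod_{p\in\Sigma'}\phi_p(\mathbf d\mathbf n).
\end{equation}

Let $h_\infty^+(y)$ be the supremum of $h_\infty(y\prod_j\lambda_j(c_j)^{-1})$ over $\mathbf c\in[1,2]^J$, and let $\phi^+_\infty$ be its density. Then $\phi_\infty(\mathbf n)\ll\phi_\infty^+(\mathbf c\mathbf n)$ for such $\mathbf c$. Comparing each term with an integral over a unit cube, we find for \emph{any} positive reals $Q'_j$ that
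\begin{equation}\label{eq:cube}
\sum_{\mathbf n\in(\ZZ\setminus0)^J}\phi_\infty(\mathbf n/\mathbf Q')\ll\mu_\infty(h_\infty^+)\prod_jQ_j'.
\end{equation}
Assume now that every $h_p$ is $T(\ZZ_p)$-invariant. Then $\phi_p(\mathbf d\mathbf n)$, for $p\in\Sigma'$, depends only on the $\Sigma'$-part of $\mathbf n$. Fix that part, sum over the rest by \eqref{eq:cube}, and then sum over the $\Sigma'$-part. The inner sum in \eqref{eq:unfold} is then
\begin{equation}\label{eq:inner}
\ll\prod_j\frac{Q_j}{d_j}\cdot\mu_\infty(h_\infty^+)\prod_{p\in\Sigma'}\frac{\mu_p(h_p)}{(1-p^{-1})^{|J|}},
\end{equation}
with an implied constant independent of $h$ and $\Sigma'$.

(1): Majorize $|h|$ by a standard function with $T(\ZZ_p)$-invariant factors, and use \eqref{eq:eps} and \eqref{eq:inner}. For the second claim, add $p$ to $\Sigma'$ and take $h_p=\one_E$.

(2): By (1) we may assume $h$ is standard. By \eqref{eq:inner}, the part of $h$ on which $|\prod_jf_j|_v<\varepsilon$ for some $v\in\Sigma'$ contributes $o_{\varepsilon\to0}(1)$, uniformly in $\sigma$. So we may assume $h_v\in C_c(V(\QQ_v))$ for $v\in\Sigma'$. Then $\phi_\infty$ is continuous with compact support, and the $\phi_p$ for $p\in\Sigma'$ are locally constant with compact support. For fixed $\mathbf d$, the inner sum in \eqref{eq:unfold} is a Riemann sum over finitely many arithmetic progressions. Divided by $\prod_j(Q_j/d_j)$, it tends to $\prod_{v\in\Sigma'}\mu_v(h_v)$. Conclude by \eqref{eq:eps}, \eqref{eq:inner}, and dominated convergence.
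\end{proof}

\begin{corollary}\label{cor:upper}
Let $h\in C_c(Y(\ad))$ and $\sigma\in\overline C$. Then $\nu_\sigma(|h|)\ll_h1$. If $p$ is large and $E\subseteq Y(\ZZ_p)$ is compact, open, and $B(\ZZ_p)$-stable, then $\nu_\sigma(|h|\one_E)\ll_h\mu_p(E)$. Finally, $\nu_\sigma(h)=0$ unless $\pair{\chi_j}{\sigma}\ge-O_h(1)$ for all $j$.
\end{corollary}

\begin{proof}
Let $n$ range over a compact neighborhood of the identity in $N(\RR)\times N(\widehat\ZZ)$. Since $\sigma\in\overline C$, the elements $sns^{-1}$ stay in a fixed compact set. So there is $h^+\in C_c(Y(\ad))$, independent of $\sigma$, with $|h(xs^{-1})|\le h^+(xns^{-1})$. The condition $y_p\in E$ is preserved by $n$. Now integrate over $n$ and use Proposition~\ref{prop:average}(1). For the last claim, note that if $h(xs^{-1})\ne0$, then $f_j(x)$ is a nonzero rational number with bounded denominator and of size $O_h(e^{\pair{\chi_j}{\sigma}})$.
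\end{proof}

\section{Removing the average}\label{sec:remove}

The goal of this section is the following result.

\begin{theorem}\label{thm:box}
Along any deep sequence, $\nu_\sigma(h)\to\mu(h)$ for all $h\in C_c(Y(\ad))$.
\end{theorem}

By Corollary~\ref{cor:upper}, we may pass to a subsequence and assume that $\nu_\sigma$ converges vaguely to a Radon measure $\nu$. We must show that $\nu=\mu$.

\subsection{Symmetries of the limit}

\begin{lemma}\label{lem:inv}
The measure $\nu$ is invariant under $R(\ad)$ and $B(\QQ)$, and
\begin{equation}\label{eq:const}
\int_{[N]}\nu(n\cdot h)\,dn=\int_{[N\cap L]}\nu(n\cdot h)\,dn=\mu(h).
\end{equation}
\end{lemma}

\begin{proof}
Let $K_f$ be a small compact open subgroup of $R(\ad_f)$. Choose a compact set $K_\infty\subseteq R(\RR)$ with $R(\ad)=R(\QQ)K_\infty K_f$. Given $r\in R(\ad)$, write $s^{-1}rs=\gamma r'$ with $\gamma\in R(\QQ)$ and $r'\in K_\infty K_f$. Since $V(\QQ)\gamma=V(\QQ)$, we have $\nu_\sigma(r\cdot h)=\nu_\sigma(sr's^{-1}\cdot h)$. By \eqref{eq:deep}, the set $sK_\infty s^{-1}$ shrinks to the identity. As $K_f$ is arbitrarily small, uniform continuity of $h$ and Corollary~\ref{cor:upper} give
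\begin{equation}\label{eq:Rinv}
\sup_{r\in R(\ad)}|\nu_\sigma(r\cdot h)-\nu_\sigma(h)|\to0 .
\end{equation}
This holds uniformly as $h$ runs over translates of one function by a compact set. In particular, $\nu$ is $R(\ad)$-invariant. Each $\nu_\sigma$ is invariant under $(B\cap L)(\QQ)$, which commutes with $s$. So $\nu$ is $B(\QQ)$-invariant.

Finally, $\overline\nu_\sigma(h)=\int_{[N]}\nu_\sigma(sns^{-1}\cdot h)\,dn$. Write $n=rn'$ with $r\in R(\ad)$ and $n'\in(N\cap L)(\ad)$, so that $sns^{-1}=(srs^{-1})n'$. Then \eqref{eq:const} follows from \eqref{eq:Rinv} and Proposition~\ref{prop:average}(2).
\end{proof}

\begin{lemma}\label{lem:Linv}
The measure $\nu$ is invariant under $L(\QQ)$.
\end{lemma}

\begin{proof}
Call a subset $W\subseteq Y$ \emph{negligible} if $e^{-\pair{\kappa}{\sigma}}\sum_{x\in W\cap Y(\QQ)}|h(xs^{-1})|\to0$ along our sequence, for every $h\in C_c(Y(\ad))$. Negligible sets are closed under subsets, finite unions, and translation by $L(\QQ)$. The count over $(VP)(\QQ)$ is $L(\QQ)$-invariant. So it suffices to show that each $B$-orbit $O\ne V$ in $VP$ is negligible. We may assume that $O$ has a rational point, and we use induction on its codimension.

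Take $\alpha$ and $O'$ from Lemma~\ref{lem:raise}. It suffices to show that $Ow_\alpha\cap O'$ is negligible. If $O'\ne V$, this holds by induction. Suppose $O'=V$. Then it suffices to show that the closed set
\[
\mathcal W=\{y\in Y(\ad):\ y_p\in\overline Ow_\alpha\text{ for all primes }p\}
\]
is $\nu$-null, since it contains $xs^{-1}$ for every rational point $x$ of $Ow_\alpha$. Let $\mathcal E$ be the set of $y\in Y(\ad)$ such that, for all but finitely many $p$, the reduction of $y_p$ does not lie in $O(\FF_p)$. By Lemma~\ref{lem:disjoint}, $\mathcal W\subseteq\mathcal E$.

The orbit $O$ is geometrically irreducible of codimension one. So the points reducing into it have $\mu_p$-measure $\gg1/p$, and $\mu(\mathcal E)=0$ by the second Borel--Cantelli lemma. But $\mathcal E$ is $N(\ad)$-invariant, since an element of $N(\ad)$ lies in $N(\ZZ_p)$ for almost all $p$. So \eqref{eq:const} gives $\nu(\mathcal E)=0$.
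\end{proof}

\begin{lemma}\label{lem:bounded}
For $h\in C_c(Y(\ad))$ and $g\in P(\ad)$, we have $|\nu(g\cdot h)|\ll_h|\kappa(g)|^{-1}$.
\end{lemma}

\begin{proof}
Both sides are left invariant under $R(\ad)$ and $L(\QQ)$. So by \eqref{eq:siegel} we may take $g=nak$ with $n\in\mathfrak F$, $a\in A^+$, and $k\in\mathfrak K$. For $n'\in\mathfrak F$ we have
\[
n'ak=g\cdot k^{-1}(a^{-1}n^{-1}n'a)k,
\]
and the last factor stays in a fixed compact set. Hence there is $h^+\in C_c(Y(\ad))$, independent of $g$ and $n'$, with $|\nu(g\cdot h)|\le\nu(n'ak\cdot h^+)$. Integrate over $n'\in\mathfrak F$. By \eqref{eq:const} and \eqref{eq:muinv}, the result is $\ll\mu(ak\cdot h^+)=|\kappa(g)|^{-1}\mu(h^+)$.
\end{proof}

\subsection{The nonzero harmonics}
List the positive roots $\beta_1,\dots,\beta_l$ of $L$ in order of nondecreasing height. Let $N_i$ be generated by $R$ and the root groups of $\beta_i,\dots,\beta_l$. Then $N_1=N$ and $N_{l+1}=R$. Each $N_i$ is normal in $B$, and $N_i/N_{i+1}$ is central in $N/N_{i+1}$. Put
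\[
\nu^{(i)}(h)=\int_{[N_i]}\nu(n\cdot h)\,dn .
\]
This measure is invariant under $B(\QQ)$ and $N_i(\ad)$, and it satisfies the bound of Lemma~\ref{lem:bounded}. By Lemma~\ref{lem:inv}, $\nu^{(1)}=\mu$ and $\nu^{(l+1)}=\nu$. So Theorem~\ref{thm:box} follows from the next result.

\begin{proposition}\label{prop:step}
If $\nu^{(i)}=\mu$, then $\nu^{(i+1)}=\mu$.
\end{proposition}

\begin{proof}
Write $\beta=\beta_i$, $u=u_\beta$, and $\nu'=\nu^{(i+1)}$.

\emph{Step 1: Fourier coefficients.} For $a\in\QQ$, let
\[
I_a(h)=\int_{\ad/\QQ}\nu'(u(z)\cdot h)\,\psi(-az)\,dz .
\]
By hypothesis $I_0=\mu$. It suffices to prove that $I_a=0$ for $a\ne0$, since then the continuous function $z\mapsto\nu'(u(z)\cdot h)$ is the constant $\mu(h)$.

We have $|I_a(h)|\le\mu(|h|)$. So $I_a=F_a\mu$ for a Borel function $F_a$ with $|F_a|\le1$. For $b\in B(\QQ)$ we have $b^{-1}u(z)b\in u(z/\beta(b))N_{i+1}(\ad)$, whence $I_a(b\cdot h)=I_{a\beta(b)}(h)$. As $\mu$ is $B(\QQ)$-invariant, this means that
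\begin{equation}\label{eq:cov}
F_a(yb)=F_{a/\beta(b)}(y)\qquad(b\in B(\QQ))
\end{equation}
for almost all $y$. For $h\ge0$, the function $a\mapsto I_a(h)$ is positive definite on $\QQ$. So for almost all $y$,
\begin{equation}\label{eq:pd}
a\mapsto F_a(y)\text{ is positive definite, with }F_0(y)=1 .
\end{equation}
Only countably many conditions are involved. After setting $F_a=\one_{a=0}$ on a $B(\QQ)$-invariant null set, we may assume that \eqref{eq:cov} and \eqref{eq:pd} hold everywhere.

Fix $a\ne0$ and a nonzero standard function $h$. Enlarge $\Sigma$ so that $h_p$ is the indicator of $Y(\ZZ_p)$ for $p\notin\Sigma$. By \eqref{eq:cov}, $I_a(n\cdot h)$ and $F_a(yn^{-1})$ are functions of $n\in[N]$, and the first is continuous. It therefore suffices to show, for each $\Xi\in C([N])$, that
\[
I:=\int_{[N]}\Xi(n)I_a(n\cdot h)\,dn=\int\Phi\,h\,d\mu
\]
vanishes, where $\Phi(y)=\int_{[N]}\Xi(n)F_a(yn^{-1})\,dn$. In the rest of the proof, implied constants may depend on $h$ and $\Xi$.

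\emph{Step 2: Inserting a prime.} Take $j_0$ and $\lambda$ from Lemma~\ref{lem:num}, and put $e=-\pair{\beta}{\lambda}\ge1$. For $p\notin\Sigma$, let $E_p=E_p(\mathbf k)$ with $k_j=\delta_{jj_0}$. Under the probability measure proportional to $h\mu$, the events $y_p\in E_p$ are independent. By Lemma~\ref{lem:local}, their probabilities satisfy $\pi_p\asymp1/p$ for large $p$. Let
\[
I(p)=\pi_p^{-1}\int\Phi\,h\,\one_{E_p}\,d\mu .
\]
The functions $\one_{E_p}-\pi_p$ are orthogonal and $\Phi$ is bounded. So Bessel's inequality gives $\sum_p\pi_p|I(p)-I|^2<\infty$, as in the Tur\'an--Kubilius inequality. Let $\mathcal P_M$ be the set of primes in $(M,2M]$. Since $\sum_p1/p$ diverges, the average of $|I(p)-I|^2$ over $\mathcal P_M$ tends to zero along some sequence of $M\to\infty$. It remains to prove that
\begin{equation}\label{eq:goal}
\frac1{|\mathcal P_M|}\sum_{p\in\mathcal P_M}I(p)\to0\qquad(M\to\infty).
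\end{equation}

\emph{Step 3: Moving the prime into the frequency.} Let $t=\lambda(p)\in T(\QQ)$, so that $\beta(t)=p^{-e}$. Let $y_p\in E_p$ and $y_p'\in V(\ZZ_p)$ be random points, each distributed according to normalized $\mu_p$. Then $f(y_p)$ and $f(y'_pt)$ are both uniformly distributed on the same coset of $(\ZZ_p^\times)^J$. So we can couple $y_p$ and $y'_p$ in such a way that $f(y_p)=f(y_p't)$. By Lemma~\ref{lem:structure}(3), we then have $y_p=y_p'tn_p$ for some $n_p\in N(\QQ_p)$, which we choose measurably.

At each place $v\ne p$, substitute $y_v=y_v't$. Then $y=y'tn_p$, where $n_p$ is viewed in $N(\ad)$. The map $n\mapsto t^{-1}ntn_p$ is a measure-preserving bijection of $[N]$. So \eqref{eq:cov} gives
\[
\Phi(y)=\int_{[N]}\Xi(t^{-1}ntn_p)F_a(y'n^{-1}t)\,dn=\int_{[N]}\Xi(t^{-1}ntn_p)F_{ap^e}(y'n^{-1})\,dn .
\]
At places outside $\Sigma\cup\{p\}$, the substitution preserves $Y(\ZZ_v)$ and $\mu_v$. At the places of $\Sigma$, it replaces $h$ by
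\[
k_p=|\kappa(t_\Sigma)|\,(t_\Sigma\cdot h),
\]
where $t_\Sigma\in T(\ad)$ equals $t$ on $\Sigma$ and $1$ elsewhere. Take the expectation over the coupling, conditionally on $y'_p$, and rename $y'$ as $y$. We obtain
\begin{equation}\label{eq:moved}
I(p)=\int_{[N]}\int k_p(y)\,\Xi_p(y_p,n)\,F_{ap^e}(yn^{-1})\,d\mu(y)\,dn,
\end{equation}
where $\Xi_p(\cdot,n)$ vanishes off $V(\ZZ_p)$, and for $y'_p\in V(\ZZ_p)$ we have
\[
\Xi_p(y_p',n)=\frac{\mu_p(Y(\ZZ_p))}{\mu_p(V(\ZZ_p))}\;\EE\bigl[\Xi(t^{-1}ntn_p)\bigm|y'_p\bigr].
\]
All we need is that $\Xi_p\ll1$, and that $\Xi_p$ depends on $y$ only through $y_p$.

Let $g=\lambda(M)\in T(\RR)$. For $p\in\mathcal P_M$ we have $t_\Sigma=gc_p$, where $c_p$ lies in a fixed compact subset $\mathfrak C$ of $\prod_{v\in\Sigma}T(\QQ_v)$. Thus
\begin{equation}\label{eq:kp}
k_p=|\kappa(g)|\,(g\cdot h_{c_p}),\qquad\text{where }h_c=|\kappa(c)|\,(c\cdot h).
\end{equation}
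Write $\Xi_p=\Xi_p^\flat+\Xi_p^\sharp$, where $\Xi^\flat_p(n)$ is the mean of $\Xi_p(\cdot,n)$ over $Y(\ZZ_p)$. We bound the two contributions to \eqref{eq:goal} separately.

\emph{Step 4: The part of mean zero.} Choose $h^+$ standard, with the same factors as $h$ outside $\Sigma$, such that $h_c\le h^+$ for all $c\in\mathfrak C$. Then $k_p\le k^+:=|\kappa(g)|(g\cdot h^+)$, and $\mu(k^+)=\mu(h^+)$. By \eqref{eq:pd} and Herglotz's theorem, $m\mapsto F_{am}(yn^{-1})$ is the Fourier transform of a probability measure on $\RR/\ZZ$. Hence
\[
\Bigl|\sum_{p\in\mathcal P_M}k_p(y)\Xi^\sharp_p(y_p,n)F_{ap^e}(yn^{-1})\Bigr|\le\sup_\theta\Bigl|\sum_{p\in\mathcal P_M}k_p(y)\Xi_p^\sharp(y_p,n)e^{2\pi ip^e\theta}\Bigr| .
\]
Fix $n$ and $(y_v)_{v\in\Sigma}$, and let the other components of $y$ vary in $\prod_{v\notin\Sigma}Y(\ZZ_v)$. Then $k_p(y)$ and $k^+(y)$ are constant. The coefficients on the right are independent, of mean zero, and $O(k^+(y))$. By Lemma~\ref{lem:SZ}, the contribution of $\Xi_p^\sharp$ to \eqref{eq:goal} is $\ll(\log M/|\mathcal P_M|)^{1/2}$, which tends to zero.

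\emph{Step 5: The mean.} The contribution of $\Xi^\flat_p$ to \eqref{eq:goal} is
\begin{equation}\label{eq:mean}
\ll\sup_{n\in N(\ad)}\frac1{|\mathcal P_M|}\sum_{p\in\mathcal P_M}|I_{ap^e}(n\cdot k_p)| .
\end{equation}
For any fixed $h'\in C_c(Y(\ad))$, Parseval's identity and Lemma~\ref{lem:bounded} give
\[
|\kappa(g)|^2\sum_{a'\in\QQ}|I_{a'}(ng\cdot h')|^2=|\kappa(g)|^2\int_{\ad/\QQ}|\nu'(u(z)ng\cdot h')|^2\,dz\ll_{h'}1,
\]
uniformly in $n$ and $M$. Let $\varepsilon>0$. The family $\{h_c:c\in\mathfrak C\}$ is compact in $L^1(\mu)$, so each $h_c$ is within $\varepsilon$ of one of finitely many members $h'$. Replacing $h_{c_p}$ by such an $h'$ in \eqref{eq:kp} changes $I_{ap^e}(n\cdot k_p)$ by at most $\varepsilon$, by \eqref{eq:muinv}. The frequencies $ap^e$ are distinct. So by the Cauchy--Schwarz inequality, \eqref{eq:mean} is at most $\varepsilon+O_\varepsilon(|\mathcal P_M|^{-1/2})$. This proves \eqref{eq:goal}.
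\end{proof}

\begin{corollary}\label{cor:subvar}
Along a deep sequence, the points of any proper closed subset $W\subset V$ contribute $o(1)$ to $\nu_\sigma(h)$.
\end{corollary}

\begin{proof}
Fix a prime $p$. The set of $y$ with $y_p\in\overline W(\QQ_p)$ is closed and $\mu$-null. Now apply Theorem~\ref{thm:box}.
\end{proof}

\section{Final reductions}\label{sec:final}

\subsection{Sieving out the unstable locus}
Say that $y\in Y(\ad)$ is \emph{$p_0$-bad} if, for some prime $p>p_0$, the component $y_p$ is integral and reduces into $Z$. The set $Z$ is not $B$-stable, so Corollary~\ref{cor:upper} does not apply to this condition directly.

\begin{proposition}\label{prop:sieve}
Let $h\in C_c(Y(\ad))$, and let $p_0$ be large. Along any deep sequence,
\[
\limsup\nu_\sigma(|h|\one_{p_0\text{-bad}})\ll1/p_0,
\]
where the implied constant does not depend on $p_0$.
\end{proposition}

\begin{proof}
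By \eqref{eq:deep}, there is $\delta>0$ such that $K=e^{\delta|\sigma|}$ satisfies $K\gamma(s)\le1$ for all roots $\gamma$ of $R$. Let $t$ run over $\ZZ^k\cap[1,K]^k$. Then the adelic points $s\mathbf r(t)^{-1}s^{-1}$ stay in a fixed compact set. Substitute $x\mathbf r(t)$ for $x$ in the sum defining $\nu_\sigma$, and average over $t$. For some standard $h^+$ independent of $\sigma$ and $p_0$, we get
\[
\nu_\sigma(|h|\one_{p_0\text{-bad}})\le e^{-\pair{\kappa}{\sigma}}\sum_{x\in V(\QQ)}h^+(xs^{-1})\,\Delta(x),
\]
where $\Delta(x)$ is the proportion of $t$ for which $x\mathbf r(t)$ is $p_0$-bad. In a fixed affine embedding of $\widehat X$, the relevant $x$ have bounded denominators and size $K^{O(1)}$.

A closed subset of $\Aff^k_{\FF_p}$ of bounded degree and codimension at least $m$ contains the reduction of $t$ for a proportion $O((p^{-1}+K^{-1})^m)$ of our $t$. We now split the primes $p>p_0$ into four cases, using Lemma~\ref{lem:unstable} modulo $p$.

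\emph{Case 1: $x$ reduces into $Z^\flat$.} We bound the proportion by $1$. By Corollary~\ref{cor:upper}, the total contribution is $\ll\sum_{p>p_0}p^{-2}$.

\emph{Case 2: $x$ reduces into $D\setminus Z^\flat$.} The proportion is $O(p^{-1}+K^{-1})$. By Corollary~\ref{cor:upper}, the terms $p^{-1}$ contribute $\ll\sum_{p>p_0}p^{-2}$. At most $O(\log K)$ primes divide the numerator of $\prod_jf_j(x)$, so the terms $K^{-1}$ contribute $o(1)$.

\emph{Case 3: $x$ reduces into $V$, and $p\le K$.} The proportion is $O(p^{-2})$, and the total contribution is again $O(1/p_0)$.

\emph{Case 4: $x$ reduces into $V$, and $p>K$.} Let $W_k\subseteq V\times\Aff^k$ be the set of $(x,t)$ with $t\in Z_x$. Define $W_{i-1}\subseteq V\times\Aff^{i-1}$, by descending induction, as the set of points whose whole fiber $\Aff^1$ lies in $W_i$. Each $W_i$ is closed of codimension at least $2$, and $W_0=V\cap Z^\flat=\emptyset$. So the projection of $W_i$ to $V\times\Aff^{i-1}$ lies in the zero set of a nonzero polynomial $G_i(x;t_1,\dots,t_{i-1})$, with coefficients in $\Cox(X)$.

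By Corollary~\ref{cor:subvar}, we may ignore those $x$ for which some $G_i(x;\cdot)$ vanishes identically. For any other $x$, all the values $G_i(x;t_1,\dots,t_{i-1})$ are nonzero, outside a proportion $O(1/K)$ of the $t$. Suppose that these values are nonzero, and that $(x,t)$ reduces into $W_k$ modulo $p$. Then for some $i\ge1$, the point $(x,t_1,\dots,t_i)$ reduces into $W_i$ while $(x,t_1,\dots,t_{i-1})$ does not reduce into $W_{i-1}$. Fix $i$ and $t_1,\dots,t_{i-1}$. The prime $p>K$ divides the numerator of $G_i(x;t_1,\dots,t_{i-1})$, which is of size $K^{O(1)}$. So there are $O(1)$ choices for $p$. For each of them, $t_i$ lies in $O(1)$ classes modulo $p$, and so takes $O(1)$ values. Hence this case contributes $o(1)$.
\end{proof}

\subsection{Summing over multi-heights}\label{sub:sum}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Bigness was shown in \S\ref{sec:back}. If \eqref{eq:main} holds for $H_0$ and all $\Psi$, then it holds for all $H$ and $\Psi$, by a partition of unity on whose pieces $H/H_0$ is nearly constant \cite[Proposition 3.3]{Pey}. So let $H=H_0$. By the Stone--Weierstrass theorem, we may assume that $\Psi=\prod_v\Psi_v$ with $\Psi_v\ge0$, where $\Psi_p$ is locally constant for all $p$ and equals $1$ for $p\notin\Sigma$.

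Let $w\in C_c(\fa)$ be nonnegative with integral $1$, and put $c_w=\int w(\sigma)e^{\pair{\kappa}{\sigma}}\,d\sigma$. Define
\[
\mathcal N(\sigma)=\sum_{x\in X^\circ(\QQ)}\Psi(x)\,w(\mathbf h(x)-\sigma).
\]
Let $h$ be the standard function with $h_\infty=\Psi_\infty\cdot(w\circ\eta)$ on $\Tor(\RR)$, extended by zero, and with $h_p=\Psi_p\one_{\Theta_p}$ for $p\in\Sigma$. For $p\notin\Sigma$, let $h_p$ be the indicator of $Y(\ZZ_p)$. The function $h_\infty$ has compact support because $X(\RR)$ is compact. Then $2^\rho\mathcal N(\sigma)$ is the sum of $h(ys^{-1})$ over the $y\in\Tor(\QQ)$ that lie over $X^\circ$ and do not reduce into $Z$ at any $p\notin\Sigma$.

Apply Corollary~\ref{cor:upper} in each chamber. We find that $\mathcal N(\sigma)\ll e^{\pair{\kappa}{\sigma}}$ for all $\sigma\in\fa$. A point that satisfies a fixed system of linear inequalities up to $O(1)$ lies within $O(1)$ of the solution set \cite{Hof}. So by \eqref{eq:cone}, $\mathcal N$ is supported within a bounded distance of $\Lambda^\vee$.

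Now let $\sigma$ run through a deep sequence in some chamber. Impose the conditions $y_p\in\Tor(\ZZ_p)$ for $p\le p_0$ with $p\notin\Sigma$, and apply Theorem~\ref{thm:box} and Corollary~\ref{cor:subvar}. Then let $p_0\to\infty$, using Proposition~\ref{prop:sieve}. By \eqref{eq:tam}, we obtain
\begin{equation}\label{eq:allheights}
e^{-\pair{\kappa}{\sigma}}\mathcal N(\sigma)\to2^{-\rho}\mu_\infty(h_\infty)\prod_p\mu_p(\Psi_p\one_{\Theta_p})=c_w\,\tau_{H_0}(\Psi).
\end{equation}

Fix $u_0\in\fa$ with $\pair{\kappa}{u_0}=1$. Write the points with $\pair{\kappa}{\sigma}\le\log\HB$ as $\sigma=(\log\HB)u-zu_0$, where $\pair{\kappa}{u}=1$ and $z\ge0$. Then $d\sigma=(\log\HB)^{\rho-1}du\,dz$, where $du=d\sigma/d\kappa$. We have $\mathcal N(\sigma)/\HB\ll e^{-z}$. Since $-K_X$ is big, the support of $\mathcal N$ confines $u$ to a fixed bounded set.

Fix $u$ and $z$, and let $\HB\to\infty$. If $u\notin\Lambda^\vee$, then $\mathcal N(\sigma)$ is eventually zero. If $u$ lies in a chamber and in the interior of $\Lambda^\vee$, then $\mathcal N(\sigma)/\HB\to c_w\tau_{H_0}(\Psi)e^{-z}$ by \eqref{eq:allheights}. The remaining $u$ form a null set. By dominated convergence,
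\[
\frac1{\HB(\log\HB)^{\rho-1}}\int_{\pair{\kappa}{\sigma}\le\log\HB}\mathcal N(\sigma)\,d\sigma\to c_w\,\alpha(X)\,\tau_{H_0}(\Psi).
\]
If $w$ is supported where $|\pair{\kappa}{\cdot}|\le\varepsilon$, then $c_w=1+O(\varepsilon)$. The integral then lies between the sums of $\Psi$ over the points of $X^\circ(\QQ)$ with $H_0\le e^{-\varepsilon}\HB$ and with $H_0\le e^{\varepsilon}\HB$. Let $\varepsilon\to0$.
\end{proof}

\begin{remark}
Formula \eqref{eq:allheights} is the multi-height asymptotic proposed in \cite[Question 4.8]{Pey2}, for the heights of \S\ref{sub:heights} and for all interior directions outside finitely many hyperplanes.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:quot}]
Let $G_0$ be the image of the given group in the automorphism group of $X_0$. Generic Borel stabilizers are still connected. The Cox ring of $X_0$ is finitely generated, and the action of a finite cover of $G_0$ lifts to $\widehat X_0$, commuting with the N\'eron--Severi torus $S_1$ of $X_0$ \cite[\S4]{Bri}. The lifted action and $S_1$ generate a split reductive group $G$, which is a central extension of $G_0$ by $S_1$. A Borel subgroup of $G$ has a dense orbit in $\widehat X_0$. Its generic stabilizers map isomorphically onto those in $G_0$, since $S_1$ acts freely on the torsor.

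Let $S\subseteq G$ be the preimage of $S_0$, a subtorus of a split maximal torus. Let $\Tor$ be the preimage of $X_0^{\rm ss}$ in the universal torsor of $X_0$. Then $\Tor\to X$ is an $S$-torsor, and $X$ is smooth and projective. The complement of $\Tor$ in the factorial variety $\widehat X_0$ has codimension at least $2$. So $\Tor$ has trivial Picard group and constant units. It follows that $\Pic(X_{\overline\QQ})$ is the character group of $S$, and that $\Cox(X)=\Gamma(\Tor,\mathcal O)=\Cox(X_0)$; cf.~\cite{HK}. Thus $X$ has a spherical torsor.
\end{proof}

\section{Examples}\label{sec:examples}

Condition (3) of Definition~\ref{def:main} says that the weights of the rational $B$-eigenfunctions form a saturated sublattice of the character group of $T$. This is easy to check in practice. With $S_0=1$, Corollary~\ref{cor:quot} includes the split toric varieties, flag varieties, and horospherical varieties, and the smooth two-sided compactifications of split reductive groups. Below we concentrate on examples in which $S$ need not be central.

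\begin{example}\label{ex:coll}
Let $3\le m\le n$, and let $\PP$ be the projective space of $m\times n$ matrices. The space $X_0$ of complete collineations is obtained from $\PP$ by blowing up the loci of rank at most $1,2,\dots,m-1$ in turn \cite{Vai}. It is smooth and spherical under $\GL_m\times\GL_n$. The weights of the leading principal minors form part of a basis of the character group, so generic Borel stabilizers are connected.

Let $S_0$ be the torus of row and column scalings, acting faithfully on $\PP$. A linearization is given by positive rational margins $r_i$ and $c_j$, each family summing to $1$. Choose them close to $1/m$ and $1/n$, with no nonempty proper subsum of the $r_i$ equal to a subsum of the $c_j$. A matrix is semistable if and only if its support carries a nonnegative real matrix with these margins. The support is then a connected bipartite graph, so the stabilizer in $S_0$ is trivial. Since $r_i+c_j<1$, every matrix with at most one zero entry is semistable. The quotient $X_1=\PP^{\rm ss}/S_0$ is the smooth toric variety of a transportation polytope.

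For an ample class on $X_0$ close to the pullback from $\PP$, the set $X_0^{\rm ss}$ is the preimage of $\PP^{\rm ss}$ \cite{Rei}. Its complement contains no divisor, because every center of blowup contains the all-ones matrix. So Manin's conjecture holds for $X=X_0^{\rm ss}/S_0$. This variety has dimension $(m-1)(n-1)$. It is obtained from $X_1$ by blowing up a point of the open torus orbit, followed by the images of the higher rank loci.

The variety $X$ has no nonzero vector field. Indeed, by Blanchard's lemma its connected automorphism group acts faithfully on $X_1$, and it fixes the point blown up first. The connected automorphism group of $X_1$ is its torus, since no matrix entry has the same degree as another monomial in the entries. That torus acts freely on its open orbit.
\end{example}

\begin{example}
Let $n\ge5$ and $2\le k\le n-2$, with $\gcd(k,n)=1$. Take $X_0=\Gr(k,n)$, and let $S_0$ be the diagonal torus of $\PGL_n$ with the symmetric linearization. The quotient $X$ is the moduli space of stable configurations of $n$ ordered points in $\PP^{k-1}$. Semistable configurations are stable by coprimality, and $S_0$ acts freely on the corresponding locus. Any unstable divisor would be the zero set of a Pl\"ucker coordinate. But a general configuration with $k$ points in a hyperplane is stable, since $k/n<(k-1)/k$. So Corollary~\ref{cor:quot} applies, with $\rho=n$. The case $(k,n)=(2,5)$ is the split quintic del Pezzo surface of \cite{Bre,BDW}.
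\end{example}

\begin{example}
Let $X$ be a smooth projective variety whose Cox ring has homogeneous generators $x_1,\dots,x_n,y_1,\dots,y_m$, with $n\ge5$, and the single relation $x_1x_2+\dots+x_{n-1}x_n$ (for $n$ even) or $x_1x_2+\dots+x_{n-2}x_{n-1}+x_n^2$ (for $n$ odd). These are the split intrinsic quadrics; see \cite{FH} for a classification in Picard rank two. Let $G$ be the product of $\GG_m^m$ and the connected similitude group of the quadratic form. Its diagonal torus contains $S$. The basic eigenfunctions are $x_1,y_1,\dots,y_m$, and their weights form part of a basis. So Theorem~\ref{thm:main} applies, in every dimension and Picard rank.
\end{example}

\end{document}
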